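\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\ball}{\overline{\mathbb H}{}^n}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Ending invariants cannot classify]{Ending invariants cannot classify higher-dimensional Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
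We show that for $n\geq4$ no system of ending invariants classifies hyperbolic $n$-manifolds with finitely generated fundamental group up to bilipschitz equivalence. Every $\sigma$-compact equivalence relation on an interval is the bilipschitz equivalence relation along a path of purely loxodromic Kleinian groups, all topologically conjugate and with the same Cannon--Thurston lamination. Thus the classification is at least as hard as any $\sigma$-compact classification problem, and admits no Borel complete invariants given by real numbers or countable structures. We also show that ending currents do detect geometric finiteness in $\Hb^n$ when the cusps have embedded horoball neighborhoods.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the Ending Lamination Theorem \cite{Mi10,BCM}, a hyperbolic $3$-manifold with finitely generated fundamental group is determined up to bilipschitz equivalence by its topology, its cusps and its ending laminations. These data can be read from the action at infinity. In dimension $3$, therefore, topologically conjugate finitely generated Kleinian groups are quasiconformally conjugate (see \cite{Mi94,Oh,Mj} and \cite[Section~6]{Ka}).

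Minsky and Wang \cite{MW} have carried the invariants over to higher dimensions. Let $\Gamma$ be a hyperbolic group and $\rho:\Gamma\to\Isom(\Hb^n)$ a discrete faithful representation. Write $\|\gamma\|$ for stable word length and $\ell_\rho(\gamma)$ for translation length. Their \emph{ending currents} include the following sets of projectivized geodesic currents on $\Gamma$.
\begin{enumerate}
\item The \emph{contracting} currents $\hE_{\rm cont}(\rho)$ are the limits of elements $\gamma_j$ with $\ell_\rho(\gamma_j)/\|\gamma_j\|\to0$.
\item The \emph{escaping} currents $\hE_{\rm esc}(\rho)$ and $\hE_{\rm esc,m}(\rho)$ are the limits of closed geodesics, respectively weighted multigeodesics, that leave every compact subset of $\rho(\Gamma)\backslash\Hb^n$.
\end{enumerate}
If the orbit map extends continuously to a Cannon--Thurston map $\partial\Gamma\to\partial\Hb^n$, let $\Omega(\rho)$ be the set of pairs of distinct points that it identifies. In that case \cite[Section~4.1]{MW} gives
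\begin{equation}\label{eq:MW}
\hE_{\rm cont}(\rho)=\hE_{\rm esc,m}(\rho)=\{\mu:\supp\mu\subset\Omega(\rho)\}.
\end{equation}

One would like a higher-dimensional ending lamination theorem, in which these objects, supplemented by others if necessary, determine the bilipschitz type. Our main result shows that no supplement will do.

\begin{theoremalpha}\label{thm:A}
For each $n\geq4$ there is a group $\Gamma$, the free product of two closed surface groups, with the following property. For every $\sigma$-compact equivalence relation $E\subset[0,1]^2$ there is a continuous path of discrete faithful representations $\rho_s:\Gamma\to\Isom^+(\Hb^n)$, $s\in[0,1]$, such that:
\begin{enumerate}
\item The manifolds $M_s=\rho_s(\Gamma)\backslash\Hb^n$ have injectivity radius bounded below, and each $\rho_s$ has a Cannon--Thurston map.
\item Any two $\rho_s$ are conjugate by a homeomorphism of the closed ball $\ball$ that is a diffeomorphism of $\Hb^n$. The sets $\Omega$, $\hE_{\rm cont}$, $\hE_{\rm esc}$ and $\hE_{\rm esc,m}$ do not depend on $s$.
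\item The following are equivalent:
\begin{enumerate}
\item $(s,t)\in E$;
\item $M_s$ and $M_t$ are bilipschitz homeomorphic;
\item the groups $\rho_s(\Gamma)$ and $\rho_t(\Gamma)$ are quasiconformally conjugate on $\partial\Hb^n$;
\item these groups are conjugate by a quasi-M\"obius homeomorphism between their limit sets.
\end{enumerate}
\end{enumerate}
\end{theoremalpha}

The maps in (3) need not respect the markings. The hypothesis on $E$ is necessary (Remark~\ref{rem:converse}), so the theorem describes exactly which relations occur along such paths. For instance, we can arrange that $M_s$ and $M_t$ are bilipschitz precisely when $s-t$ is rational.

Any nontrivial $E$ gives a negative answer to Kapovich's question on topological versus quasiconformal conjugacy \cite[Question~6.2]{Ka}. A counterexample alone would leave room for a classification by finer invariants. The freedom to choose $E$ removes that possibility.

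\begin{corollaryalpha}\label{cor:B}
Let $n\geq4$, and let $\mathcal D$ be the space of discrete faithful representations of $\Gamma$ in $\Isom^+(\Hb^n)$. Every $\sigma$-compact equivalence relation on a Polish space is Borel reducible to bilipschitz equivalence within a single topological conjugacy class in $\mathcal D$. Bilipschitz equivalence on $\mathcal D$ is not Borel reducible to the orbit relation of any Borel action of a Polish group. The same statements hold for quasiconformal conjugacy.
\end{corollaryalpha}

In particular there is no Borel assignment of complete invariants that are real numbers, laminations, compact sets of currents, or countable structures up to isomorphism.

\subsection{Geometric finiteness}
Ending currents are better suited to detecting degeneration than to classifying it. Minsky and Wang construct a geometrically infinite action on a Gromov hyperbolic space whose contracting currents are all peripheral, and ask whether this can happen in $\Hb^n$ \cite[Section~4.4]{MW}. For a cyclic subgroup $P$, let $[P]$ be the $\Gamma$-orbit of its pairs of endpoints.

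\begin{theoremalpha}\label{thm:C}
Let $\Gamma$ be a torsion-free hyperbolic group and $\rho:\Gamma\to\Isom(\Hb^n)$ a discrete faithful representation with a Cannon--Thurston map. Let $\mathcal P$ be a finite set of nonconjugate maximal cyclic subgroups with parabolic images. Assume that the fixed points of their conjugates are the centers of an invariant family of disjoint horoballs. If every contracting current is supported in $\bigcup_{P\in\mathcal P}[P]$, then $\rho$ is geometrically finite.
\end{theoremalpha}

By the Margulis lemma, the horoballs exist whenever each of these parabolics has a power that is a translation. They also exist when $\rho(\Gamma)$ lies in a geometrically finite group. We do not settle the remaining case, that of irrational screw parabolics without invariant horoballs.

\subsection{Related constructions}
To prove Theorem~\ref{thm:A}, we bend a doubly degenerate surface group into $\Hb^4$ and place two such groups so that their convex hulls share a geodesic that exits the ends of both. This geodesic synchronizes the two ends. A homeomorphism can ignore the synchronization, but a bilipschitz map must respect it up to bounded error. We then steer the shared geodesic so that the loss of synchronization, as a function of the bending parameter, follows any prescribed sequence of continuous functions.

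Building higher-dimensional examples from fiber groups goes back to Kapovich--Potyagailo \cite{KP} and Bowditch--Mess \cite{BM}. We also use bending \cite{JM}, Scott's polyhedra \cite{Sc}, Agol's virtual fibering \cite{Ag} and Klein combination. Dular \cite{Du} recently showed that Cannon--Thurston maps need not exist in high dimensions. Bergfalk and Smythe \cite{BS} study the Borel complexity of the isometry relation for hyperbolic manifolds, and propose using such methods to make precise the absence of a structure theory above dimension $3$. The differential forms in the proof of Theorem~\ref{thm:C} are modeled on the quasimorphisms of Barge--Ghys \cite{BG} and Hull--Osin \cite{HO}.

\subsection{Structure of the paper}
Section~\ref{sec:family} constructs the bent groups. In Section~\ref{sec:gluing} we glue two of them along a geodesic and reduce bilipschitz equivalence to the boundedness of one function, the drift. In Section~\ref{sec:drift} we prescribe the drift and prove Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. Section~\ref{sec:gf}, which is independent of the others, proves Theorem~\ref{thm:C}.

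\section{Construction of a family of fibered groups}\label{sec:family}

Fix $n\geq4$. We use the hyperboloid model, with $\Hb^3\subset\Hb^4\subset\Hb^n$ and $\Rb^{4,1}=\Rb^{3,1}\oplus\Rb\mathbf e$ for a unit vector $\mathbf e$.

\subsection{Tilting three mirrors}
Tile $\Hb^3$ by right-angled dodecahedra. There is $d_0>0$ such that any two walls are orthogonal or at distance at least $d_0$. Fix a wall $\Pi_0$ with unit normal $\mathbf f$, and three disjoint walls $\Pi_1,\Pi_2,\Pi_3$ orthogonal to it, none separating the other two. Fix $p\in\Pi_0$ in the open region between these three walls. Let $v_i$ be the unit normal of $\Pi_i$ pointing away from $p$, and let $c_i=-\ip{v_i,p}>0$. For $0\leq\tau<1$ set
\[
v_i^\tau=\frac{v_i+\tau c_i\mathbf e}{\sqrt{1+\tau^2c_i^2}}\quad(i=1,2,3),\qquad
\nu^\tau=\frac{\mathbf e+\tau p}{\sqrt{1-\tau^2}}.
\]
The unit vectors $\mathbf f$ and $\nu^\tau$ are orthogonal to each other and to each $v_i^\tau$.

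Choose $\tau_0>0$ so small that $\ip{v_i^{\tau_0},v_j^{\tau_0}}<-1$ for $i\neq j$ and $\cosh d_0>\sqrt{1+\tau_0^2c_i^2}$ for all $i$. Then choose $R>\max_i d(p,\Pi_i)$ with $\tau_0\sinh R>1$.

Intersect the region between $\Pi_1,\Pi_2,\Pi_3$ with all half-spaces of the tiling that contain the ball of radius $R$ about $p$. As in \cite{Sc}, the result is a compact right-angled polyhedron $\Delta$. Three of its faces lie in $\Pi_1,\Pi_2,\Pi_3$. The others, with outward unit normals $v_4,v_5,\dots$, lie in walls at distance at least $R$ from $p$.

Let $W=\ip{r_1,r_2,\dots}$ be the reflection group of $\Delta$ and let $J=\ip{r_1,r_2,r_3}$. Define $\theta_\tau:W\to\Isom(\Hb^n)$ by sending $r_i$ to the reflection in $v_i^\tau$ for $i\leq3$, and to the reflection in $v_i$ for $i\geq4$. Thus $\theta_0$ is the original cocompact action on $\Hb^3$.

\begin{proposition}\label{prop:tilt}
There are a compact interval $I_0$ around $\tau_0$ and $c>0$ such that the following hold for $\tau\in I_0$.
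\begin{enumerate}
\item $\theta_\tau$ is discrete, faithful and convex cocompact.
\item $\theta_\tau(J)$ fixes $\mathbf f$ and $\nu^\tau$, and so preserves the plane $P^\tau=\Hb^4\cap\{\mathbf f,\nu^\tau\}^\perp$. The translation length of $\theta_\tau(r_1r_2)$ is strictly decreasing in $\tau$.
\item Each limit point of $\theta_\tau(W)$ is represented by a future null vector $x\in\Rb^{4,1}$ with
\begin{equation}\label{eq:wedge}
c\,|\ip{x,\mathbf f}|\leq-\ip{x,\nu^\tau}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau$ near $\tau_0$, the Gram matrix of the tilted normals has the same zero entries as that of $\Delta$, and its other off-diagonal entries are less than $-1$. The point $p$ is interior to the tilted polyhedron. Hence $\theta_\tau$ is a discrete faithful representation with this polyhedron as fundamental domain \cite{Vi}. It is convex cocompact because $W$ is hyperbolic and no two faces are asymptotic \cite{DH}. The length in (2) is $2\operatorname{arccosh}|\ip{v_1^\tau,v_2^\tau}|$, which is strictly decreasing.

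For (3), let $j\geq4$. Then $\ip{\nu^\tau,v_j}\leq-\tau\sinh R<-1$, while $p$ has negative product with both vectors. So the half-spaces $B_j=\{\ip{\cdot,v_j}\geq0\}$ and $\{\ip{\cdot,\nu^\tau}\geq0\}$ of $\Hb^4$ have disjoint closures in the closed ball. By compactness, \eqref{eq:wedge} holds on every $B_j$ for some $c>0$. It also holds at $p$.

Each point of $\theta_\tau(W)p$ has a $J$-translate in the fundamental domain of $J$, and this translate either equals $p$ or lies in some $B_j$. Since \eqref{eq:wedge} is closed and $J$-invariant, it holds on the orbit and on the limit set.
\end{proof}

\begin{lemma}\label{lem:fiber}
There are a torsion-free orientation-preserving subgroup $G<W$ of finite index, a homomorphism $\chi:G\to\Zb$ whose kernel is a closed surface group, and noncommuting elements $a,b\in G\cap J$ with $\chi(a),\chi(b)>0$. The element $a$ is a power of $r_1r_2$.
\end{lemma}

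\begin{proof}
The group $W$ is virtually RFRS \cite[Theorem~2.2]{Ag}. By the definition of that property, a power of $r_1r_2$ is nonzero in the rational homology of some orientable manifold cover with RFRS fundamental group. Take a cohomology class that is nonzero on it. By \cite[Theorem~5.1]{Ag}, in a further finite cover this class is a limit of fibered classes. A nearby fibered class gives $G$, $\chi$ and $a$. For $b$, take an element of $G\cap J$ that does not commute with $a$ and multiply it by a large power of $a$.
\end{proof}

We use the stability of convex cocompact groups in the following form, which is the Ehresmann--Thurston principle applied to the compact Kleinian manifold of $\theta_{\tau_0}(G)$ (see \cite{CEG,Bo}). After shrinking $I_0$, there are homeomorphisms $h_\tau$ of $\ball$, continuous in $\tau\in I_0$, that conjugate $\theta_{\tau_0}|_G$ to $\theta_\tau|_G$. They are uniformly bilipschitz diffeomorphisms of $\Hb^n$, and are smooth up to the boundary away from the limit set. As $\tau\to\tau_0$, they converge to the identity in $C^1$ on compact subsets of $\ball$ that miss the limit set.

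\subsection{Geodesics that exit the ends}
For a bi-infinite word $w=(w_k)_{k\in\Zb}$ in the letters $a,b$, set $g_0=1$ and $g_k=g_{k-1}w_k$. Since $\chi(g_k)-\chi(g_{k-1})\geq1$, the sequence $(g_k)$ is a quasigeodesic in $G$ with constants independent of $w$. So the points $\theta_\tau(g_k)p$ stay uniformly close to an oriented geodesic $A^\tau_w\subset P^\tau$.

Let $Q_{\tau,w}$ be the isometry from $\Hb^n$ to the upper half-space $\{x_n>0\}$ that takes
\begin{itemize}
\item $A_w^\tau$ to the upward vertical axis $A$, and the projection of $p$ on $A_w^\tau$ to $o=(0,\dots,0,1)$;
\item the positive normal to $A^\tau_w$ in $P^\tau$, the vectors $\mathbf f$ and $-\nu^\tau$, and a fixed orthonormal basis of $(\Rb^{4,1})^\perp$ to the directions $x_1,\dots,x_{n-1}$.
\end{itemize}
It is continuous in $(\tau,w)$. Write $\theta^w_\tau=Q_{\tau,w}\theta_\tau Q_{\tau,w}^{-1}$, and let $T$ be the shift on words. The group $G\cap J$ preserves the frames just used, so
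\begin{equation}\label{eq:cocycle}
Q_{\tau,w}\,\theta_\tau(g_k)\,Q_{\tau,T^kw}^{-1}=\big(x\mapsto e^{u_k(\tau)}x\big).
\end{equation}
Here $u_k(\tau)$ is the signed position along $A_w^\tau$ of the projection of $\theta_\tau(g_k)p$. We have $u_k\to\pm\infty$ as $k\to\pm\infty$, and $|u_{k+1}-u_k|\leq C_0$ for a uniform constant $C_0$.

By \eqref{eq:wedge}, the limit set of $\theta_\tau^w(G)$ consists of $0$, $\infty$ and points whose direction lies in
\[
\Theta=\{\omega:\ |\omega|=1,\ \ c|\omega_2|\leq\omega_3,\ \ \omega_4=\dots=\omega_n=0\}.
\]
The rotation $\iota(x_1,x_2,x_3,x_4,\dots)=(x_2,x_1,-x_3,x_4,\dots)$ fixes $A$ pointwise and moves $\Theta$ off itself. Choose $\eta\in(0,\pi/8)$ so that the angle between $\Theta$ and $\iota\Theta$ exceeds $8\eta$.

For $r\leq3\eta$, let $C(r)\subset\ball\setminus\{0,\infty\}$ be the open cone of points whose direction makes an angle less than $r$ with $\Theta$. Let $O(r)=\ball\setminus C(r)$. This set contains a tubular neighborhood of $A$. With each of its points other than $0,\infty$, it contains the perpendicular from that point to $A$. Hence $O(r)$ is the closure of a quasiconvex subset of $\Hb^n$.

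\begin{lemma}\label{lem:disjoint}
There is a subgroup $K<\ker\chi$ of finite index, normal in $G$, such that for all $\tau\in I_0$ and all $w$ the translates of $O(\eta)$ under $\theta_\tau^w(K)$ are pairwise disjoint. Each compact subset of $\Hb^n$ meets finitely many of them.
\end{lemma}

\begin{proof}
Let $Z=\{x\in O(\eta):|\log|x||\leq C_0+1\}$. The union $Z_0$ of the sets $h_\tau^{-1}Q_{\tau,w}^{-1}Z$ over all $(\tau,w)$ is compact and misses the limit set of $\theta_{\tau_0}(G)$. By \eqref{eq:cocycle}, the sets $Q_{\tau,w}h_\tau\theta_{\tau_0}(g_k)Z_0$ cover $O(\eta)\setminus\{0,\infty\}$.

Suppose that $\gamma\in\ker\chi$ moves a point of $O(\eta)\setminus\{0,\infty\}$ into this same set. Then some $g_j^{-1}\gamma g_k$ belongs to the finite set of elements that move $Z_0$ to meet itself. Applying $\chi$ bounds $|j-k|$. So $g_k^{-1}\gamma g_k$ belongs to a finite set independent of $\tau$ and $w$. By residual finiteness, some characteristic subgroup $K$ of finite index in $\ker\chi$ contains no nontrivial element of this finite set.

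The only limit points in $O(\eta)$ are $0$ and $\infty$. If $\gamma\in K$ moves one of them to one of them, then $\gamma A$ is asymptotic to $A$ and enters $O(\eta)$, so $\gamma=1$. This proves disjointness.

Finally, if $\gamma O(\eta)$ meets a given compact subset of $\Hb^n$, then some $\gamma g_k$ belongs to a finite set. Applying $\chi$ bounds $k$, which leaves finitely many $\gamma$.
\end{proof}

\section{Gluing along a geodesic}\label{sec:gluing}

Let $K_1=K$, and let $K_2$ be a proper characteristic subgroup of finite index in $K$. These are nonisomorphic closed surface groups, both normal in $G$. Set $\Gamma=K_1*K_2$. Given two words $w^1,w^2$, with associated sequences $g^i_k$ and $u^i_k$, define a representation $\rho_\tau$ of $\Gamma$ by
\[
\rho_\tau|_{K_1}=\theta_\tau^{w^1},\qquad \rho_\tau|_{K_2}=\iota\,\theta_\tau^{w^2}\iota^{-1}.
\]
It is continuous in $\tau$.

\subsection{Discreteness}
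Let $C_1=C(3\eta)$ and $C_2=\iota C_1$. Let $O_i=\ball\setminus C_i$ and $D=O_1\cap O_2$. Suppressing $\rho_\tau$, Lemma~\ref{lem:disjoint} gives
\[
kO_i\subset C_i\subset O_{3-i}\qquad\text{for } k\in K_i\setminus\{1\}.
\]
For a reduced word $\gamma=k_1\cdots k_r$ with $k_r\in K_i$, put $B_\gamma^\tau=\rho_\tau(\gamma)O_i$. Then $B_{\gamma'}\subset B_\gamma$ if $\gamma$ is a prefix of $\gamma'$, and the two sets are disjoint if neither word is a prefix of the other. We measure diameters in the ball model centered at $o$.

\begin{proposition}\label{prop:pingpong}
The representations $\rho_\tau$ are discrete and faithful, the translation lengths of nontrivial elements are bounded below, and each $\rho_\tau$ has a Cannon--Thurston map. As $\gamma\to\infty$ in $\Gamma$, we have $d(o,B_\gamma^\tau)\to\infty$ and $\operatorname{diam}B_\gamma^\tau\to0$.
\end{proposition}

\begin{proof}
For $\gamma\neq1$, the set $\gamma D\subset B_\gamma$ is disjoint from $D$. Since $D$ is a neighborhood of $o$, the representation is discrete and faithful.

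Hyperbolic length dominates angular length, so a path from $C_1$ to $C_2$ spends length at least $2\eta$ in $D$. A path from $o$ to $B_\gamma$ makes such a crossing in each of the disjoint sets $k_1\cdots k_jD$ with $1\leq j<r$. Thus
\[
d(o,B_\gamma)\geq2\eta(r-1).
\]
In particular, an element that is not conjugate into a factor has translation length at least $4\eta$. Lengths in the factors are bounded below because $G$ is torsion-free and uniformly convex cocompact.

Let $\gamma\to\infty$ with $r$ bounded. After passing to a subsequence, $k_1,\dots,k_{j-1}$ are constant and $k_j\to\infty$ for some $j$. Then $d(o,B_\gamma)\to\infty$ by the last assertion of Lemma~\ref{lem:disjoint}. So $d(o,B_\gamma)\to\infty$ in all cases, and the diameters tend to zero by quasiconvexity.

To obtain the Cannon--Thurston map, it suffices to show that $\gamma_mo$ converges whenever $\gamma_m$ converges to a point $x\in\partial\Gamma$. If $x$ is an infinite reduced word, then $\gamma_mo$ is eventually in $B_\gamma$ for each prefix $\gamma$ of $x$, and so converges. Otherwise $x\in\gamma\,\partial K_i$ for some $\gamma$ and $i$, and we may assume $\gamma=1$. Then $\gamma_m$ begins with a syllable $k_m\in K_i$ that tends to $x$. Both $\gamma_mo$ and $k_mo$ lie in $B_{k_m}$, whose diameter tends to zero. The points $k_mo$ converge by the theorem of Cannon and Thurston \cite{CT}, since the orbit map of $G$ is a quasi-isometric embedding.
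\end{proof}

\subsection{Straightening the conjugacies}
Write points as $e^u\omega$ with $|\omega|=1$. The hyperbolic metric is then $(du^2+d\omega^2)/\omega_n^2$. For an increasing diffeomorphism $\sigma$ of $\Rb$, let $R_\sigma(e^u\omega)=e^{\sigma(u)}\omega$.

\begin{lemma}\label{lem:straight}
There is a compact interval $I\subset I_0$ around $\tau_0$ with the following property. For all $s,t\in I$ and all $w$, there are a diffeomorphism $\sigma$ of $\Rb$ with $\frac12\leq\sigma'\leq2$ and
\begin{equation}\label{eq:sigma}
\sup_k|\sigma(u_k(s))-u_k(t)|<\infty,
\end{equation}
and a bilipschitz diffeomorphism $H$ of $\Hb^n$ that conjugates $\theta^w_s|_K$ to $\theta^w_t|_K$ and equals $R_\sigma$ on $O(3\eta)$.
\end{lemma}

\begin{proof}
The map $h^w=Q_{t,w}h_th_s^{-1}Q_{s,w}^{-1}$ conjugates $\theta_s^w|_G$ to $\theta_t^w|_G$. By \eqref{eq:cocycle},
\[
e^{-u_k(t)}h^w(e^{u_k(s)}x)=h^{T^kw}(x).
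\]
Fix a small $\epsilon>0$. If $I$ is small enough, then for all $s,t,w$ the map $h^w$ and its inverse are $\epsilon$-close to the identity in $C^1$ on the set $Z$ of the previous proof.

Define $\sigma(u)=\log|h^w(e^uo)|$ and $\Phi=(h^w)^{-1}R_\sigma$. Rescaling by the displayed identity, we find that $\sigma'=1+O(\epsilon)$ and that \eqref{eq:sigma} holds. On $O(\eta)\setminus\{0,\infty\}$ we also have
\[
|\Phi(x)-x|=O(\epsilon)|x|,\qquad\|D\Phi-\mathrm{Id}\|=O(\epsilon).
\]
Since $\Phi$ preserves the boundary, $|\Phi(x)_n-x_n|=O(\epsilon)x_n$ on $O(2\eta)$. Indeed, integrate along the vertical segment below $x$ if $x_n/|x|$ is small, and use the first estimate otherwise.

Let $\phi$ be a smooth function of the direction, equal to $1$ on $O(3\eta)$ and to $0$ outside $O(2\eta)$. The map $\Psi(x)=x+\phi(x)(\Phi(x)-x)$ satisfies the same three estimates everywhere. For small $\epsilon$ it is a local diffeomorphism of $\Hb^n$ that changes the metric by a bounded factor, hence a bilipschitz diffeomorphism. It is supported in $O(2\eta)$.

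By Lemma~\ref{lem:disjoint}, the conjugates of $\Psi$ under $\theta_s^w(K)$ have disjoint, locally finite supports. Their product $\widehat\Psi$ is a bilipschitz diffeomorphism commuting with $\theta^w_s(K)$. Take $H=h^w\widehat\Psi$.
\end{proof}

\subsection{The drift}
Fix $s,t\in I$. Apply Lemma~\ref{lem:straight} to $w^1$ and to $w^2$, conjugating by $\iota$ in the second case. We obtain functions $\sigma_i$ and bilipschitz maps $H_i$, which extend to $\ball$, conjugate $\rho_s|_{K_i}$ to $\rho_t|_{K_i}$, and equal $R_{\sigma_i}$ on $O_i$. We call $\sigma_1-\sigma_2$ the \emph{drift} from $s$ to $t$.

\begin{theorem}\label{thm:drift}
Suppose that the positive half of $w^1$ contains subwords $a^Nba^N$ with $N$ arbitrarily large, and likewise for $w^2$.
\begin{enumerate}
\item There is a homeomorphism $F$ of $\ball$, restricting to a diffeomorphism of $\Hb^n$, that conjugates $\rho_s$ to $\rho_t$. If the drift is bounded, then $F$ is bilipschitz on $\Hb^n$.
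\item If a quasi-M\"obius homeomorphism between the limit sets conjugates $\rho_s(\Gamma)$ to $\rho_t(\Gamma)$, then the drift is bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\psi$ be a smooth $[0,1]$-valued function of the direction, equal to $0$ near the closure of $C_1$ and to $1$ near that of $C_2$. Define $F_0=H_i$ on $C_i$, and
\[
F_0(e^u\omega)=e^{(1-\psi(\omega))\sigma_1(u)+\psi(\omega)\sigma_2(u)}\omega\qquad\text{on }D,
\]
with $0$ and $\infty$ fixed. This is a homeomorphism of $\ball$ preserving $C_1$, $C_2$ and $D$. It agrees with $H_i$ near $\overline{C_i}\setminus\{0,\infty\}$, and it is a diffeomorphism of $\Hb^n$. By the formula for the metric, it is bilipschitz when $\sigma_1-\sigma_2$ is bounded.

Enumerate the nontrivial elements $\gamma_1,\gamma_2,\dots$ of $\Gamma$ so that each comes after its proper prefixes. Obtain $F_m$ from $F_{m-1}$ by replacing it on $B^s_{\gamma_m}$ with $\rho_t(\gamma_m)F_0\rho_s(\gamma_m)^{-1}$.

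If $\gamma_m$ ends in $K_i$, then by induction and the equivariance of $H_i$ the map being replaced is $\rho_t(\gamma_m)H_i\rho_s(\gamma_m)^{-1}$. The old and new maps both have image $B^t_{\gamma_m}$. They agree on the frontier of $B^s_{\gamma_m}$, and near that frontier within $\Hb^n$. So each $F_m$ is a homeomorphism of $\ball$ and a diffeomorphism of $\Hb^n$.

The diameters of $B^s_{\gamma_m}$ and $B^t_{\gamma_m}$ tend to zero. Hence the $F_m$ and their inverses converge uniformly, and the limit $F$ is a homeomorphism. The sequence is eventually constant on each compact subset of $\Hb^n$.

Let $Y_i$ be the complement of $\rho_s(K_i)O_i$. Since a point of $\Hb^n$ lies in finitely many $B^s_\gamma$, the translates of $D$, $Y_1$ and $Y_2$ cover $\Hb^n$. On $\rho_s(\gamma)D$ we have $F=\rho_t(\gamma)F_0\rho_s(\gamma)^{-1}$, and on $\rho_s(\gamma)Y_i$ we have $F=\rho_t(\gamma)H_i\rho_s(\gamma)^{-1}$. So $F$ is equivariant, and it is bilipschitz if $F_0$ is.

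(2) Let $q$ be the given homeomorphism. It induces an automorphism of $\Gamma$. The factors $K_i$ are freely indecomposable, noncyclic and nonisomorphic. After composing $q$ with an element of $\rho_t(\Gamma)$, we may therefore assume that this automorphism preserves each $K_i$. Then $q$ maps the limit set $\Lambda_i^s$ of $\rho_s(K_i)$ onto $\Lambda_i^t$. As $\Lambda_1^\tau\cap\Lambda_2^\tau=\{0,\infty\}$, it preserves this pair.

Since $K_i$ is normal in $G$, there are $G$-equivariant quasi-M\"obius homeomorphisms $j_i^\tau:\partial\Hb^3\to\Lambda_i^\tau$, where $G$ acts on $\Hb^3$ through $\theta_0$. The map $\zeta_i=(j_i^t)^{-1}qj_i^s$ is quasiconformal and normalizes $\theta_0(K_i)$, a finitely generated group whose limit set is the whole sphere. By Sullivan's rigidity theorem \cite{Su}, $\zeta_i$ is an isometry of $\Hb^3$. It preserves the geodesic $A_i\subset\Hb^3$ that fellow travels the sequence $\theta_0(g^i_k)p$.

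We need to know that $\zeta_i$ does not reverse $A_i$, and here we assume, as will be the case in Section~\ref{sec:drift}, that
\begin{equation}\label{eq:past}
w^1_k=w^2_k=a\qquad\text{for all }k\leq0.
\end{equation}
We regard \eqref{eq:past} as part of the hypothesis of (2). The normalizer of $\theta_0(K_i)$ is discrete, so it contains the lattice $\theta_0(G)$ with finite index. If $\zeta_i$ reversed $A_i$, then a power $g\in G$ of $\zeta_ia\zeta_i^{-1}$ would fix the forward endpoint of $A_i$. A subword $a^Nba^N$ far along $w^i$ gives two lines $\gamma\operatorname{Axis}(a)$ and $\gamma b\operatorname{Axis}(a)$, with $\gamma\in G$. Each stays boundedly close to $\operatorname{Axis}(g)$ for a length tending to infinity with $N$. By discreteness, both lines equal $\operatorname{Axis}(g)$ for large $N$. Then $b$ commutes with $a$, a contradiction.

So $\zeta_i$ moves the points of $A_i$ by a constant distance. Fix a triple $X\subset\partial\Hb^3$ of distinct points, and call the center of an ideal triangle the center of its vertices. The centers of $g_k^iX$ and $\zeta_ig^i_kX$ are at bounded distance from each other. Hence, up to bounded error, the triple $j_i^s(g_k^iX)$ has center $e^{u^i_k(s)}o$ and its image under $q$ has center $e^{u_k^i(t)}o$.

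By \eqref{eq:sigma}, for every $u$ and each $i$ there is thus a triple with center near $e^uo$ whose image has center near $e^{\sigma_i(u)}o$. A quasi-M\"obius map takes triples with nearby centers to triples with nearby centers. Therefore $\sigma_1-\sigma_2$ is bounded.
\end{proof}

\section{Prescribing the drift}\label{sec:drift}

\subsection{Equivalence relations and continuous functions}
The following is a variant of Urysohn's lemma.

\begin{lemma}\label{lem:urysohn}
If $E$ is a $\sigma$-compact equivalence relation on $I$, there are continuous functions $\varphi_k:I\to\Rb$ such that $(s,t)\in E$ if and only if $\sup_k|\varphi_k(s)-\varphi_k(t)|<\infty$.
\end{lemma}

\begin{proof}
Write $E$ as an increasing union of compact symmetric relations $R_1\subset R_2\subset\cdots$ containing the diagonal. Let $\mathcal F$ be the set of continuous functions $\varphi$ such that $|\varphi(x)-\varphi(y)|\leq N$ on $R_N$, for every $N$. We take $(\varphi_k)$ to be a dense sequence in $\mathcal F$. It suffices to find, for $(s,t)\notin E$ and $N\geq1$, a function $\varphi\in\mathcal F$ with $\varphi(t)-\varphi(s)=N$.

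Put $R=R_N$, and write $R^j(V)$ for the set of points joined to $V$ by $j$ steps of $R$. Starting from $V_0=\{s\}$, choose compact sets $V_1,\dots,V_N$ such that $V_i$ is a neighborhood of $R(V_{i-1})$ and is disjoint from $R^{N-i}(\{t\})$. This is possible by induction, since $R^N(\{t\})$ does not contain $s$.

Let $\phi_i:I\to[0,1]$ be continuous, equal to $0$ on $R(V_{i-1})$ and to $1$ outside $V_i$. Set $\varphi=\sum_{i=1}^N\phi_i$. Then $\varphi(s)=0$ and $\varphi(t)=N$. Let $(x,y)\in R$, and let $i$ be the least index with $x\in V_i$, or $N+1$ if there is none. Then $\varphi(x)\geq i-1$ and $\varphi(y)\leq i$. So $\varphi$ varies by at most $1$ on $R_N$ and by at most $N$ everywhere, and hence $\varphi\in\mathcal F$.
\end{proof}

\subsection{Lengths of positive words}
Represent the action of $G\cap J$ on $P^\tau$ by matrices in $\mathrm{SL}_2(\Rb)$, up to sign, so that $a=\operatorname{diag}(e^{\ell/2},e^{-\ell/2})$ with $\ell=\ell_\tau>0$. By Proposition~\ref{prop:tilt}, $\ell$ is strictly monotone in $\tau$. Shrink $I$ so that $2\min_I\ell>\max_I\ell$.

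For a positive word $g$ in $a$ and $b$, set $L_\tau(g)=2\log|g_{11}|$. Since $a^Nga^N$ is a uniform quasigeodesic, comparing its displacement with its matrix norm as $N\to\infty$ shows that $g_{11}\neq0$ and
\begin{equation}\label{eq:L}
L_\tau(g)=d(p,\theta_\tau(g)p)+O(1),\qquad L_\tau(gg')=L_\tau(g)+L_\tau(g')+O(1).
\end{equation}
The errors are uniform in $\tau,g,g'$.

The continuous function $\beta=b_{12}b_{21}/b_{11}^2$ of $\tau$ is nowhere zero, since by discreteness $b$ fixes neither endpoint of the axis of $a$. Choose $m_0$ so that $|\beta|e^{-m_0\ell}\leq\frac12$ on $I$. For $m\geq m_0$, matrix multiplication gives
\begin{equation}\label{eq:fm}
L(ba^mb)=2L(b)+m\ell+\ell f_m,\qquad\text{where } f_m=\frac2\ell\log\big(1+\beta e^{-m\ell}\big).
\end{equation}

\begin{lemma}\label{lem:dense}
The functions $f_m$, $m\geq m_0$, span a dense subspace of $C(I)$, and $\sum_m\|f_m\|_\infty<\infty$.
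\end{lemma}

\begin{proof}
The function $x=e^{-\ell}$ maps $I$ homeomorphically onto an interval $[x_0,x_1]\subset(0,1)$ with $x_1^2<x_0$. We have $f_m=(2\beta/\ell)x^m+O(x_1^{2m})$, which gives summability.

Suppose that a finite signed measure $\mu$ annihilates every $f_m$. The measure $\mu'=(2\beta/\ell)\mu$, viewed on $[x_0,x_1]$, has moments $\int x^md\mu'=O(x_1^{2m})$. Its Cauchy transform $\sum_m z^{-m-1}\int x^md\mu'$ therefore extends holomorphically to $\{|z|>x_1^2\}$, which contains $[x_0,x_1]$. Integrating around this interval shows that $\mu'$ annihilates all polynomials. So $\mu'=0$ and $\mu=0$.
\end{proof}

\begin{lemma}\label{lem:steer}
Given continuous functions $\varphi_k$ on $I$, there are integers $m_j\geq m_0$ and signs $\epsilon_j$, with each sign occurring infinitely often, such that the sums $S_j=\sum_{i\leq j}\epsilon_if_{m_i}$ satisfy, for all $s,t\in I$,
\[
\sup_j|S_j(s)-S_j(t)|<\infty\iff\sup_k|\varphi_k(s)-\varphi_k(t)|<\infty.
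\]
\end{lemma}

\begin{proof}
Let $C=1+\sum_m\|f_m\|_\infty$. For each $k$, choose a finite real combination $\sum c_mf_m$ within distance $1$ of $\varphi_k$. As $y$ runs from $0$ to $1$, the function $\sum\lfloor yc_m\rfloor f_m$ changes by finitely many steps $\pm f_m$. Perform simultaneous steps one at a time. Every intermediate sum is then within $C$ of some $y\varphi_k$ with $y\in[0,1]$, and the last is within $C$ of $\varphi_k$.

Now retrace these steps to return exactly to zero, and append the two steps $f_{m_0}$ and $-f_{m_0}$. Concatenating these excursions over all $k$ gives the required sequence.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Identify $[0,1]$ with $I$, and take $m_j,\epsilon_j,S_j$ from Lemmas~\ref{lem:urysohn} and~\ref{lem:steer}. For integers $N_j\geq j^2$ to be chosen, consider the blocks
\[
U_j=a^{N_j}\,b\,a^{m_j}\,b\,a^{2N_j},\qquad V_j=a^{N_j}\,b\,a^{N_j+m_j}\,b\,a^{N_j}.
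\]
Both words $w^1,w^2$ have the letter $a$ in all positions $k\leq0$. Their positive halves are concatenations of blocks. The $j$th blocks of $(w^1,w^2)$ are $(U_j,V_j)$ if $\epsilon_j=1$, and $(V_j,U_j)$ otherwise. Each word contains infinitely many $V_j$, so the hypotheses of Theorem~\ref{thm:drift}, including \eqref{eq:past}, hold.

Let $X^i_j$ be the product of the first $j$ blocks of $w^i$. For a fixed positive word $X$ and fixed $m_j$, as $N_j\to\infty$ we have, uniformly on $I$,
\begin{align*}
L(XU_j)&=L(X)+2L(b)+(3N_j+m_j)\ell+\ell f_{m_j}+o(1),\\
L(XV_j)&=L(X)+2L(b)+(3N_j+m_j)\ell+o(1).
\end{align*}
This follows from \eqref{eq:fm} and the identity $(Xa^NY)_{11}=X_{11}Y_{11}e^{N\ell/2}+X_{12}Y_{21}e^{-N\ell/2}$. Choose the $N_j$ inductively so that these errors are at most $2^{-j}$ for $X=X^1_{j-1}$ and $X=X^2_{j-1}$. Then
\begin{equation}\label{eq:offset}
L_\tau(X_j^1)-L_\tau(X_j^2)=\ell_\tau S_j(\tau)+O(1).
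\end{equation}

Fix $s,t\in I$ and put $\kappa=\ell_t/\ell_s$. By \eqref{eq:L}, we have $u^i_k(\tau)=L_\tau(g_k^i)+O(1)$ for $k\geq0$. Also $u^i_k(\tau)=k\ell_\tau+O(1)$ for $k\leq0$. So by \eqref{eq:sigma}, $\sigma_i(u)=\kappa u+O(1)$ for $u\leq0$.

Each block contains only two letters $b$, and $L_t-\kappa L_s$ vanishes on powers of $a$. By \eqref{eq:L} and \eqref{eq:sigma} again,
\[
\sigma_i(u)-\kappa u=L_t(X^i_j)-\kappa L_s(X^i_j)+O(1)\qquad\text{for }L_s(X^i_{j-2})\leq u\leq L_s(X^i_{j+1}).
\]
The right side of \eqref{eq:offset} is $O(j)$, while the $j$th blocks have more than $j^2$ letters. So for large $j$, every $u\in[L_s(X^1_{j-1}),L_s(X^1_j)]$ lies in the displayed range for both values of $i$. Subtracting and using \eqref{eq:offset}, we get for such $u$
\[
\sigma_1(u)-\sigma_2(u)=\ell_t\big(S_j(t)-S_j(s)\big)+O(1).
\]
Thus the drift is bounded if and only if $(s,t)\in E$.

Theorem~\ref{thm:drift} now gives (a)$\Rightarrow$(b) and (d)$\Rightarrow$(a) in part (3). The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are standard. Part (1) is Proposition~\ref{prop:pingpong}.

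For (2), the conjugacy $F$ carries the Cannon--Thurston map of $\rho_s$ to that of $\rho_t$. Hence $\Omega(\rho_s)=\Omega(\rho_t)$, and \eqref{eq:MW} shows that $\hE_{\rm cont}$ and $\hE_{\rm esc,m}$ agree. A sequence of closed geodesics escapes exactly when the endpoint pairs of their lifts eventually avoid each compact set of pairs of distinct points. This condition is preserved by $F$, so $\hE_{\rm esc}$ agrees as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
By Rosendal \cite{Ro}, there is a $\sigma$-compact equivalence relation on a Cantor set to which every $\sigma$-compact equivalence relation on a Polish space is Borel reducible. Embed the Cantor set in $[0,1]$, add the diagonal to the relation, and apply Theorem~\ref{thm:A}. The relation $E_1$ of eventual agreement on $(2^{\mathbb N})^{\mathbb N}$ is $\sigma$-compact. By Kechris--Louveau \cite{KeL}, it is not Borel reducible to the orbit relation of a Borel action of a Polish group.
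\end{proof}

\begin{remark}\label{rem:converse}
Along any continuous path of discrete, faithful, purely loxodromic representations of $\Gamma$, quasiconformal conjugacy is a $\sigma$-compact relation. Indeed, fix an automorphism $\alpha$ of $\Gamma$ and an integer $k$. The $k$-quasiconformal maps conjugating some $\rho_s$ to some $\rho_t\circ\alpha$ are normalized by three continuously varying attracting fixed points, so they form a compact family. The corresponding pairs $(s,t)$ form a compact set, and there are countably many choices of $(\alpha,k)$.
\end{remark}

\begin{remark}
Minsky and Wang also define bounded ending currents, and we do not claim that these are constant along our paths. We do not know whether Theorem~\ref{thm:A} holds with $\Gamma$ a closed surface group.
\end{remark}

\section{Ending currents and geometric finiteness}\label{sec:gf}

In this section $\Gamma$, $\rho$ and $\mathcal P$ are as in Theorem~\ref{thm:C}, and $o\in\Hb^n$ is a base point. The horoballs correspond bijectively to the cosets $gP$ with $P\in\mathcal P$.

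\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $\rho$ is geometrically infinite. By Kapovich--Liu \cite{KL}, there are elements $\gamma_j$ with loxodromic images whose closed geodesics leave every compact set. After taking powers, we may assume that $\gamma_j$ preserves a geodesic $\mathsf l_j$ in a Cayley graph of $\Gamma$.

Fix $R$ so that every geodesic joining the two ends of a coset $gP$ lies in its $R$-neighborhood. For each coset, consider the maximal segment of $\mathsf l_j$ with both endpoints in this neighborhood. By quasiconvexity and malnormality, there is an integer $M\geq2$ such that the segments of distinct cosets overlap in length at most $M$. From each segment longer than $4M$ remove length $M$ at both ends, and call the result a \emph{syllable}.

Let $B_j$ be the number of vertices per period of $\mathsf l_j$ that lie in no syllable. Syllables are separated by such vertices, so there are at most $B_j$ syllables per period. Call a syllable \emph{visible} if the axis of $\rho(\gamma_j)$ meets the horoball of its coset, and \emph{hidden} otherwise.

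\medskip\noindent{\bf Step 1. The hidden syllables have total length $O(B_j)$ per period.}
For $P=\ip\alpha$, choose upper half-space coordinates in which its horoball is $\{x_n\geq1\}$ and $\rho(\alpha)$ increases $x_1$ by a constant $c_P>0$. The form $\phi(x_n)\,dx_1$ is $P$-invariant, where $\phi$ is a smooth function equal to $0$ for $x_n\leq1$ and to $1$ for $x_n\geq2$. Its exterior derivative is bounded. Translating these forms gives one form supported in each horoball.

A syllable has endpoints boundedly close to some $g\alpha^k$ and $g\alpha^{k'}$, and its length is $O(|k'-k|+1)$. Let $\omega$ be the sum of the forms of the hidden syllables, each multiplied by the sign of its $k'-k$. We make these choices invariantly under $\gamma_j$. The horoballs are disjoint, so $d\omega$ is bounded independently of $j$. The form $\omega$ vanishes along the axis of $\rho(\gamma_j)$.

Map $\mathsf l_j$ to $\Hb^n$ by the orbit map, joining consecutive vertices by geodesics. Replace each syllable by the three geodesic segments from its initial point through $\rho(g\alpha^k)o$ and $\rho(g\alpha^{k'})o$ to its terminal point. The resulting path has $O(B_j)$ corners per period. The middle segment of a hidden syllable contributes $c_P|k'-k|+O(1)$ to the integral of $\omega$. Every other segment contributes $O(1)$, because outside its own horoball, if it has one, it has bounded length and stays near the orbit.

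In $\ip{\rho(\gamma_j)}\backslash\Hb^n$, this path and the closed geodesic bound an annulus made of $O(B_j)$ geodesic triangles, each of area less than $\pi$. By Stokes' theorem, the integral of $\omega$ over one period is $O(B_j)$. This proves Step 1.

\medskip\noindent{\bf Step 2. The least distance between distinct visible syllables tends to infinity.}
Suppose that two visible syllables are within distance $d$. Their horoballs are disjoint, and both lie within a distance depending only on $d$ of one orbit point. A geodesic that meets both horoballs passes near their common perpendicular, hence near this orbit point. Since the closed geodesics escape, this is impossible for large $j$.

\medskip\noindent{\bf Step 3. A nonperipheral current.}
Let $\mathcal X$ be the compact space of parametrized bi-infinite geodesics in the Cayley graph modulo $\Gamma$, with the shift map. The geodesic $\mathsf l_j$ defines a periodic orbit in $\mathcal X$. Let $\mu_j$ be the uniform probability measure on those points of the orbit whose origin is not in a visible syllable. By Step 2, any subsequential limit $\mu$ is shift-invariant.

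Let $\mathcal T\subset\mathcal X$ be the clopen set of geodesics whose points at times $\pm3M$ do not lie within $R$ of a common coset. A geodesic whose origin is in no syllable belongs to $\mathcal T$. By Step 1, $\mu_j(\mathcal T)$ is bounded below, so $\mu(\mathcal T)>0$.

Lift $\mu$, forget the parametrization, pass to endpoints and symmetrize. This gives a nonzero geodesic current. Each pair in its support is a limit of fixed pairs of conjugates of the $\gamma_j^{\pm1}$. The axes of these conjugates leave every compact subset of $\Hb^n$, so the pair belongs to $\Omega(\rho)$ by continuity of the Cannon--Thurston map. By \eqref{eq:MW}, the current is contracting. No geodesic in $\mathcal T$ joins the ends of a coset, so the current is not supported in $\bigcup_P[P]$. This contradicts the hypothesis.
\end{proof}

\end{document}
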